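\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\BB{\mathbf{B}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[$p$-Laplace systems with rough coefficients]{H\"older regularity and its failure for $p$-Laplace systems with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the $p$-Laplace system with bounded measurable coefficients in $\R^n$ are H\"older continuous whenever $|p-2|\le p/(n-1)$, for any ellipticity ratio.
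We also construct bounded discontinuous solutions for $1<p<2-2/n$ and, when $n\ge 6$, for $4+4/(n-3)<p<n$.
Thus De Giorgi's theorem extends to this system in dimension three exactly when $p\ge 4/3$, and in the singular range $p<2$ exactly when $p\ge 2-2/n$.

The H\"older estimate is deduced by blow-up from a Liouville theorem for maps that satisfy a family of inequalities instead of an equation.
\end{abstract}

\maketitle

\section{Introduction and results}

In \cite{Uh}, Uhlenbeck proved that vector valued solutions of $\dv(|Du|^{p-2}Du)=0$ are $C^{1,\alpha}$ when $p\ge2$. The case $1<p<2$ was treated in \cite{To,AF}.
This system is the standard example of a nonlinear elliptic system that is as regular as the corresponding scalar equation. General systems have singular solutions, as De Giorgi showed in \cite{DG68}.

We consider the same system with rough coefficients:
\begin{equation}\label{sys}
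\dv\bigl(|Du|^{p-2}A(x)\nabla u^j\bigr)=0\quad\mbox{in }B_1\subset\R^n,\qquad j=1,\dots,N.
\end{equation}
Here $1<p<\infty$, $u\in W^{1,p}(B_1;\R^N)$, and $A$ is a measurable $n\times n$ matrix with
\begin{equation}\label{ell}
A(x)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|\qquad\mbox{for all }\xi\in\R^n,
\end{equation}
where $0<\lambda\le\Lambda$. If $A$ is symmetric, the minimizers of
\begin{equation}\label{fun}
\int \Bigl(\sum_{j=1}^N A(x)\nabla u^j\cdot\nabla u^j\Bigr)^{p/2}dx
\end{equation}
solve a system of the form \eqref{sys}-\eqref{ell}. These are the $p$-harmonic maps into $\R^N$ for a measurable Riemannian metric.

For $N=1$, solutions of \eqref{sys} are H\"older continuous by the theorem of De Giorgi and Nash \cite{DG57,Na} and its extension to $p\ne2$ in \cite{LU}. This also covers $p=2$ for all $N$, since the system then decouples. The basic question left by these results is the following.

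\smallskip
\begin{center}
\emph{Are solutions of \eqref{sys}-\eqref{ell} continuous when $N\ge2$ and $p\neq2$?}
\end{center}
\smallskip

The first half of De Giorgi's theory, local boundedness, does extend to systems with this structure. It goes back to Meier \cite{Me}, and Behn, Diening, Nowak, and Scharle \cite{BDNS} gave a vectorial De Giorgi iteration that proves it for both local and nonlocal systems.
Continuity holds for $p>n$ by Morrey's embedding, and for $p>n-\varepsilon$ by Widman's hole filling \cite{Wi}. It can also be obtained by perturbation when $A$ is continuous or $|p-2|<\varepsilon$. In both statements $\varepsilon$ depends on $\Lambda/\lambda$.
We know of no earlier continuity theorem outside these regimes, and of no counterexample.

We show that the answer depends on $p$ and $n$. Our first result is positive.

\begin{thm}\label{thm}
Let $n\ge2$, $N\ge1$, and let $p\in(1,\infty)$ satisfy
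\begin{equation}\label{range}
|p-2|\le\frac{p}{n-1}.
\end{equation}
Then every weak solution of \eqref{sys}-\eqref{ell} is locally H\"older continuous, and
\[ \|u\|_{C^\alpha(B_{1/2})}\le C\|u\|_{L^p(B_1)},\]
where $\alpha>0$ and $C$ depend only on $n$, $N$, $p$, $\lambda$, and $\Lambda$.
\end{thm}

We record three features of this statement.
\begin{itemize}
\item For $n=2$, condition \eqref{range} holds for every $p$. For $n\ge3$ it reads
\[2-\frac2n\le p\le 2+\frac2{n-2}.\]
\item The range does not depend on $\Lambda/\lambda$ or on $N$, and it includes its endpoints.
\item By scaling, bounded solutions in all of $\R^n$ are constant in this range.
\end{itemize}

Our second result shows that the lower endpoint is sharp. It also shows that continuity can fail in the degenerate case $p>2$.

\begin{thm}\label{thm2}
Assume that either
\begin{itemize}
\item[(I)] $n\ge3$ and $1<p<2-\frac2n$, or
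\item[(II)] $n\ge6$ and $4+\frac4{n-3}<p<n$.
\end{itemize}
Then there exist a symmetric measurable $A$, satisfying \eqref{ell} for some $\lambda$ and $\Lambda$, and a minimizer $u\in W^{1,p}(B_1;\R^2)$ of \eqref{fun} with $|u|\le1$ that is discontinuous at the origin.
More precisely, the essential range of $u$ in any neighborhood of the origin contains the unit circle.
\end{thm}

With Morrey's embedding, the two theorems answer the question completely in dimensions two and three, and for $p\le 2$ in every dimension.

\begin{cor}\label{cor}
Let $N\ge2$.
\begin{itemize}
\item[(a)] For $n=3$, all solutions of all systems \eqref{sys}-\eqref{ell} are continuous if and only if $p\ge4/3$.
\item[(b)] For $n\ge2$ and $1<p\le2$, the same is true if and only if $p\ge2-2/n$.
\end{itemize}
\end{cor}

For $n\ge4$ we do not decide the exponents $p<n$ with $2+\frac2{n-2}<p\le4+\frac4{n-3}$.
Our examples have matrix coefficients, and we do not know whether they can be realized with scalar ones.

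The difficulty in Theorem \ref{thm} is the following. Convex functions $v$ of $u$ are subsolutions of a scalar equation, as in the theory of diagonal systems \cite{HW,Ca}. However, the weight in this equation is $|Du|^{p-2}$, which is not comparable to $|\nabla v|^{p-2}$.
A truncation of $v$ cuts a cap out of the range of $u$. If the cap has height $h$ and diameter $D$, the Caccioppoli inequality loses a factor $(D/h)^{|p-2|}$. When the range is a disc, this factor blows up as $h\to0$.
On the other hand, there is room for about $D/h$ disjoint caps of this shape, so one of them has a small preimage. Under \eqref{range} this gain compensates the loss.

To use this we need a range that does not change with the scale. We obtain it from the strategy that Serra used in \cite{Se} for concave nonlocal equations with rough kernels.
There, an interior estimate is proved by contradiction. One blows up at scales selected by a monotone quantity, and a Liouville theorem rules out the limit. Since the equation has no meaning for that limit, the Liouville theorem is stated for functions satisfying a short list of inequalities.
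We face the same obstruction for another reason: $|Du|^{p-2}A\nabla u^j$ does not pass to weak limits. Accordingly, our Liouville theorem involves no equation.
Its proof also uses the choice of cutoffs adapted to good spheres, together with the Sobolev inequality on spheres, which we take from Bella and Sch\"affner \cite{BS}. This is where the number $n-1$ in \eqref{range} comes from.

The solutions in Theorem \ref{thm2} have the equivariant form $u=Re^{i\theta}$ for a metric that is invariant under rotations in $\theta$. Some orbits of this metric have infinite length, and $|\nabla\theta|$ vanishes on them, as in Whitney's example \cite{Wh}.
We arrange these orbits so that the scalar function $R$ has a lower barrier that reaches the value $1$ at all scales.
Such a metric is nevertheless bi-Lipschitz equivalent to the Euclidean one. To prove this we adapt the snaking constructions that Wu \cite{Wu} and Romney and Vellis \cite{RV} used to embed Grushin planes.

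Section \ref{secL} contains the Liouville theorem. Section \ref{secB} contains the blow-up argument and the proof of Theorem \ref{thm}. The change of variables is built in Section \ref{secF}, and Theorem \ref{thm2} is proved in Section \ref{secC}. The last two sections are independent of the preceding two and have their own notation.

We adopt these conventions.
\begin{itemize}
\item Suprema and ranges are essential ones, and $\osc_E u$ is the diameter of the range of $u$ on $E$.
\item $B_r$ is the open ball centered at $0$ in $\R^n$. We write $\BB_r(z)$ for closed balls in $\R^N$, and $\BB=\BB_1(0)$.
\item $\sigma$ is the normalized surface measure on $S^{n-1}$.
\item $f\approx g$ means $C^{-1}f\le g\le Cf$, for functions or for quadratic forms.
\end{itemize}

\section{The Liouville theorem}\label{secL}

Let $K\subset\BB$ be compact and nonempty. For $y\in\BB$ and $h\ge0$ set
\[
\Phi_y(\xi)=\tfrac12|\xi|^2+y\cdot\xi,\qquad \psi(y)=\max_K\Phi_y,\qquad
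\mathcal C(y,h)=\{\xi\in K:\Phi_y(\xi)\ge\psi(y)-h\}.
\]
We call $\mathcal C(y,h)$ a cap of height $h$. We also define the compact set
\[X=\bigcup_{y\in\BB}\mathcal C(y,0).\]
It consists of the points of $K$ that are farthest from some point of $\BB$.

Fix a constant $C_0$. Given $0<h\le D$, we say that a scalar function $v$ satisfies the \emph{cap inequality} with parameters $(h,D)$ in $\Omega$ if
\begin{equation}\label{cap}
\int_{\{v>t'\}}|\nabla v|^p\eta^p\le C_0\Bigl(\frac{D}{t'-t}\Bigr)^{|p-2|}h^p\int_{\{v>t\}}|\nabla\eta|^p
\end{equation}
for all $0\le t<t'\le h$ and all Lipschitz $\eta\ge0$ with compact support in $\Omega$. This condition is invariant under dilations of $\R^n$.

\begin{thm}\label{liouville}
Let $p$ satisfy \eqref{range}. Let $u\in W^{1,p}_{\rm loc}(\R^n;\R^N)$ take values in $K$ and have the following properties.
\begin{enumerate}
\item[(i)] $\sup_{B_r}\Phi_y(u)=\psi(y)$ for all $y\in\BB$ and all $r>0$.
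\item[(ii)] If $y\in\BB$, $0<h\le D$, and $\diam\mathcal C(y,h)<D$, then $v=\Phi_y(u)-\psi(y)+h$ satisfies the cap inequality with parameters $(h,D)$ in $\R^n$.
\item[(iii)] $Du=0$ a.e. in $\{u\in X\}$.
\end{enumerate}
Then $K$ is a single point, and so $u$ is constant.
\end{thm}

Condition (i) says that the outer part of the range is the same at all scales. Conditions (ii) and (iii) are what remains of the equation after blow-up.

We will use the following consequence of the Sobolev-Poincar\'e and H\"older inequalities. Let $1\le q_1\le q_2<\infty$ with $\frac1{q_1}-\frac1{q_2}<\frac1{n-1}$. If $f\in W^{1,q_1}(S^{n-1})$ vanishes on a set of measure at least $\gamma>0$, then
\begin{equation}\label{sob}
\|f\|_{L^{q_2}}\le C\,\sigma(\{f\ne0\})^{\frac1{q_2}-\frac1{q_1}+\frac1{n-1}}\,\|\nabla f\|_{L^{q_1}},
\end{equation}
with $C=C(n,q_1,q_2,\gamma)$.

The first lemma says that a cap with a thin preimage on many spheres is not reached inside them.

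\begin{lem}\label{lemDG}
Let $p$ satisfy \eqref{range} and let $\gamma\in(0,1)$. There is $\delta=\delta(n,p,C_0,\gamma)\in(0,\frac12]$ with the following property.
Let $v\in W^{1,p}(B_2)$ satisfy the cap inequality with parameters $(h,D)$ in $B_2$, and put $s=h/D$. Suppose that $G\subset(\gamma,1)$ has measure at least $\gamma/2$ and
\[\sigma(\{v(r\,\cdot)>h/2\})\le\delta s\quad\mbox{for all }r\in G.\]
Then $v\le 3h/4$ in $B_\gamma$.
\end{lem}

\begin{proof}
Let $t_j=(\frac34-2^{-j-2})h$, so that $t_0=h/2$, and let $t_j'=(t_j+t_{j+1})/2$.
Starting from the right end of $G$, cut off consecutive pieces $G_0,G_1,\dots$ with $|G_j|=2^{-j-2}|G|$. The remaining half $G_\infty$ lies to the left of all of them.

Let $q=pn/(n-1)$. We construct $G_j'\subset G_j$ with $|G_j'|\ge|G_j|/2$, and numbers $Y_j$, such that
\begin{equation}\label{ind}
\sigma(\{v(r\,\cdot)>t_j\})\le Y_js\quad\mbox{for all }r\in G'_j.
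\end{equation}
We start with $G_0'=G_0$ and $Y_0=\delta$.

Assume \eqref{ind} for some $j$, and put $f=(v-t_j')_+$. The cutoff
\[\eta(x)=\frac{|G_j'\cap(|x|,\infty)|}{|G_j'|}\]
equals $1$ for $|x|\le r_j:=\inf G_j$. Its gradient is at most $C^{j+1}$ and vanishes a.e. in $\{|x|\notin G_j'\}$. Hence \eqref{cap} and \eqref{ind} give
\begin{equation}\label{en}
\int_{B_{r_j}}|\nabla f|^p\le C^{j+1}h^ps^{1-|p-2|}Y_j.
\end{equation}
By Chebyshev's inequality there is $G_{j+1}'\subset G_{j+1}$, of at least half its measure, such that $\int|\nabla f(r\,\cdot)|^p\,d\sigma$ obeys the same bound (with a larger $C$) for $r\in G'_{j+1}$.
For these $r$, the set $\{f(r\,\cdot)\ne0\}$ has measure at most $s/2\le1/2$. So \eqref{sob} with exponents $(p,q)$ yields
\[
\sigma(\{v(r\,\cdot)>t_{j+1}\})^{p/q}\le C^{j+1}s^{\frac pq-1+\frac p{n-1}}\,s^{1-|p-2|}\,Y_j\le C^{j+1}s^{p/q}\,Y_j.
\]
The last step uses \eqref{range} and $s\le1$. We may therefore take $Y_{j+1}=C^{j+1}Y_j^{q/p}$.

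If $\delta$ is small, then $Y_j\to0$ faster than any exponential. By \eqref{en}, the function $(v-3h/4)_+$ is constant in the ball of radius $\sup G_\infty\ge\gamma$. The constant is zero, because the function vanishes on part of each sphere with radius in $G_\infty$.
\end{proof}

The second lemma provides caps of small mass.

\begin{lem}\label{lemcaps}
Let $\nu$ be a finite Borel measure on $K$. There exist $z_0\in K$, caps $\mathcal C_i=\mathcal C(y_i,h_i)$, and numbers $D_i\to0$ such that
\[\mathcal C_i\subset\BB_{D_i/3}(z_0),\qquad 0<s_i:=h_i/D_i\le1,\]
and
\[\nu(\mathcal C_i)=O(s_i),\qquad \nu(\mathcal C_i\setminus X)=o(s_i)\qquad\mbox{as }i\to\infty.\]
\end{lem}

\begin{proof}
The function $\psi$ is convex, and $\mathcal C(y,0)=\{\nabla\psi(y)\}$ for a.e. $y$. Let $m$ be the image under $\nabla\psi$ of Lebesgue measure on $\BB$. It is concentrated on $X$.
By the Besicovitch differentiation theorem there is $z_0\in X$ in the support of $m$ such that, as $r\to0$,
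\begin{equation}\label{bes}
\nu(\BB_r(z_0))+r^N=O\bigl(m(\BB_r(z_0))\bigr),\qquad \nu(\BB_r(z_0)\setminus X)=o\bigl(m(\BB_r(z_0))\bigr).
\end{equation}
Let $L=2\sqrt N$. Since $m(\BB_r(z_0))\ge cr^N$, there are arbitrarily small $r$ with
\begin{equation}\label{doub}
m(\BB_{Lr}(z_0))\le2L^Nm(\BB_r(z_0)).
\end{equation}
Fix such an $r$. The compact set $E=\{y\in\BB:\mathcal C(y,0)\cap\BB_r(z_0)\ne\emptyset\}$ has measure $|E|=m(\BB_r(z_0))$. Put $\tau=|E|/(N2^{N+1})$. We claim that
\begin{equation}\label{incl}
\mathcal C(y,\tau r)\subset\BB_{Lr}(z_0)\quad\mbox{for some }y\in E.
\end{equation}

Suppose that the inclusion fails for a given $y\in E$. Then there are $\xi\in\mathcal C(y,\tau r)$ and $e\in\{\pm e_1,\dots,\pm e_N\}$ with $(\xi-z_0)\cdot e>2r$.
If $y'=y+te\in E$ with $t>0$, pick $z'\in\mathcal C(y',0)\cap\BB_r(z_0)$. Adding the inequalities
\[\Phi_y(\xi)\ge\Phi_y(z')-\tau r,\qquad \Phi_{y'}(z')\ge\Phi_{y'}(\xi)\]
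gives $t\,e\cdot(\xi-z')\le\tau r$, and so $t\le\tau$.
Thus $y$ lies within distance $\tau$ of the last point of $E$ on the line $y+\R e$. By Fubini's theorem, the points $y$ with this property for some $e$ have total measure at most $2N\cdot2^{N-1}\tau=|E|/2$. This proves \eqref{incl}.

Take $h=\tau r$ and $D=3Lr$. Then $s=\tau/(3L)\le1$ is a fixed multiple of $m(\BB_r(z_0))$. The lemma follows from \eqref{bes}, \eqref{doub}, and \eqref{incl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Suppose that $K$ is not a point. Apply Lemma \ref{lemcaps} to the measure
\[\nu(E)=\int_0^1\sigma(\{u(r\,\cdot)\in E\})\,dr.\]
By (i) with $y=-z_0$, the map $u$ is not a.e. equal to $z_0$ in $B_{1/2}$. Hence there are $\gamma>0$ and $G_*\subset(\gamma,\frac12)$ with $|G_*|\ge\gamma$ such that
\begin{equation}\label{away}
\sigma(\{|u(r\,\cdot)-z_0|>\gamma\})\ge\gamma\quad\mbox{for all }r\in G_*.
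\end{equation}

We take $i$ large and drop it from the notation. Constants below do not depend on $i$. Let $v=\Phi_y(u)-\psi(y)+h$ and $f=(v-h/4)_+$, so that $\{v>0\}\subset\{u\in\mathcal C\}$.
Using (ii) with $t=0$, $t'=h/4$, and a standard cutoff in $B_1$, we get
\[\int_{B_{1/2}}|\nabla f|^p\le Ch^ps^{1-|p-2|}.\]
By (iii), $\nabla f$ vanishes a.e. outside $\{u\in\mathcal C\setminus X\}$, and this set has measure $o(s)$ in $B_1$. H\"older's inequality then gives
\[\int_{B_{1/2}}|\nabla f|\le o(1)\,h\,s^{1-|p-2|/p}.\]
By Chebyshev's inequality there is $G\subset G_*$ with $|G|\ge\gamma/2$ such that, for $r\in G$,
\[\sigma(\{f(r\,\cdot)\ne0\})\le Cs,\qquad \int|\nabla f(r\,\cdot)|\,d\sigma\le o(1)\,h\,s^{1-|p-2|/p}.\]
Since $\mathcal C\subset\BB_\gamma(z_0)$, we see from \eqref{away} that $f(r\,\cdot)$ vanishes on a set of measure at least $\gamma$. So \eqref{sob} with $q_1=q_2=1$, and \eqref{range}, imply
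\[\sigma(\{v(r\,\cdot)>h/2\})\le o(1)\,s^{1+\frac1{n-1}-\frac{|p-2|}p}=o(s)\quad\mbox{uniformly for }r\in G.\]
For large $i$, Lemma \ref{lemDG} gives $v\le3h/4$ in $B_\gamma$. But (i) says that $\sup_{B_\gamma}v=h$, a contradiction.
\end{proof}

\section{Preliminary results and proof of Theorem \ref{thm}}\label{secB}

Theorem \ref{thm} reduces to the following decay of the oscillation, which we prove by blow-up.

\begin{prop}\label{propmain}
Let $p$ satisfy \eqref{range}. There is $r_*\in(0,1)$, depending only on $n$, $N$, $p$, $\lambda$, and $\Lambda$, such that every bounded solution of \eqref{sys}-\eqref{ell} satisfies
\[\osc_{B_{r_*}}u\le\tfrac12\osc_{B_1}u.\]
\end{prop}

We first derive the energy inequalities behind conditions (ii) and (iii). They hold for all $p\in(1,\infty)$, with constants depending only on $n$, $p$, $\lambda$, and $\Lambda$.

\begin{lem}\label{lemenergy}
Let $u$ solve \eqref{sys}-\eqref{ell} in an open set $\Omega$, with $|u|\le1$.
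\begin{itemize}
\item[(a)] Let $v=\Phi_y(u)-c$ with $y\in\BB$ and $c\in\R$. Assume that $v\le h$, and that $|u-\xi_0|\le D$ in $\{v>0\}$, where $0<h\le D$ and $\xi_0\in\R^N$. Then $v$ satisfies the cap inequality with parameters $(h,D)$ in $\Omega$.
\item[(b)] Let $V(\xi)=\frac12|\xi|^2+\chi(\xi)$, with $\chi$ smooth, convex, and $1$-Lipschitz. If $\varepsilon>0$ and $V(u)\le\varepsilon$ in $B_{2R}\subset\Omega$, then
\[\int_{B_R\cap\{V(u)>-\varepsilon\}}|Du|^p\le CR^{n-p}\varepsilon^{\min\{1,p-1\}}.\]
\end{itemize}
\end{lem}

\begin{proof}
Write $b=|Du|^{p-2}$, with $b=0$ where $Du=0$. Testing with $u\eta^p$ gives
\begin{equation}\label{cacc}
\int|Du|^p\eta^p\le C\int|\nabla\eta|^p.
\end{equation}
Let $V$ have the form in (b); this includes $V=\Phi_y$. Let $\phi=(V(u)-c')_+$ with $c'\in\R$. Then $|\nabla\phi|\le2|Du|$. We test with $\phi\eta^pDV(u)$ and use $D^2V\ge I$. With $P=\int b|\nabla\phi|^2\eta^p$, we find
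\[P+\int\phi|Du|^p\eta^p\le C\int b|\nabla\phi|\,\phi\,\eta^{p-1}|\nabla\eta|.\]
For $p\ge2$ we apply the Cauchy-Schwarz inequality on the right. For $p<2$ we have $b|\nabla\phi|^{2-p}\le C$, hence $b|\nabla\phi|\le C(b|\nabla\phi|^2)^{1-1/p}$, and we apply Young's inequality. We obtain
\begin{equation}\label{P}
P+\int\phi|Du|^p\eta^p\le
\begin{cases}
C\int b\,\phi^2\eta^{p-2}|\nabla\eta|^2&\mbox{if }p\ge2,\\[3pt]
C\int\phi^p|\nabla\eta|^p&\mbox{if }p<2.
\end{cases}
\end{equation}

For (b), take $\phi=(V(u)+2\varepsilon)_+$, which is at most $3\varepsilon$ in $B_{2R}$ and at least $\varepsilon$ where $V(u)>-\varepsilon$. The claim follows from \eqref{P}, together with H\"older's inequality and \eqref{cacc} when $p\ge2$.

For (a), take $\phi=(v-t)_+\le h$, and set
\[W=\int|Du|^p\phi^2\eta^p,\qquad I=\int_{\{v>t\}}|\nabla\eta|^p.\]
Testing with $(u-\xi_0)\phi^2\eta^p$ gives
\[W\le CD\,W^{1/2}P^{1/2}+CD\int|Du|^{p-1}\phi^2\eta^{p-1}|\nabla\eta|,\]
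and so, by Young's inequality,
\begin{equation}\label{W}
W\le CD^2P+CD^ph^2I.
\end{equation}

If $p\ge2$, then \eqref{P} and H\"older's inequality give
\[P\le C(D^{-2}W)^{1-2/p}(D^{p-2}h^2I)^{2/p}.\]
With \eqref{W}, this yields $P\le CD^{p-2}h^2I$. Since $|\nabla\phi|^p\le Cb|\nabla\phi|^2$ and $t'-t\le h$, we get \eqref{cap}.

If $p<2$, then \eqref{P} gives $P\le Ch^pI$. Since $h\le D$, \eqref{W} gives $W\le CD^2h^pI$. By H\"older's inequality,
\[\int_{\{v>t'\}}|\nabla v|^p\eta^p\le P^{p/2}\Bigl(\frac{W}{(t'-t)^2}\Bigr)^{1-p/2}\le C\Bigl(\frac D{t'-t}\Bigr)^{2-p}h^pI.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmain}]
If the statement fails, then for each $j\ge2$ there is a solution $\bar u_j$, with its own coefficients, such that
\[|\bar u_j|\le1\ \mbox{ in }B_1,\qquad \osc_{B_r}\bar u_j>\tfrac12\ \mbox{ for }r=j^{-2j}.\]
Let $S_j(r)$ be the range of $\bar u_j$ in $B_r$, and define
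\[\theta_j(r)=\int_{\BB}\dist(\xi,S_j(r))\,d\xi.\]
This function is nonincreasing in $r$ and bounded independently of $j$. So there is an integer $0\le i<j$ with $\theta_j(j^{-2i-2})-\theta_j(j^{-2i})\le C/j$. We blow up at the middle scale:
\[u_j(x)=\bar u_j(j^{-2i-1}x),\qquad x\in B_j.\]
Each $u_j$ solves a system \eqref{sys}-\eqref{ell} in $B_j$. Let $K_j$ and $K_j'\subset K_j$ be its ranges in $B_j$ and in $B_{1/j}$.

Along a subsequence, $K_j$ and $K_j'$ converge in Hausdorff distance. By the choice of $i$ they have the same limit $K$, and $\diam K\ge\frac12$.
By \eqref{cacc} we may also assume that $u_j\to u$ a.e. and weakly in $W^{1,p}_{\rm loc}(\R^n)$. Then $u$ takes values in $K$.
We check the hypotheses of Theorem \ref{liouville}. Given $y$ and $h$, write
\[v_j=\Phi_y(u_j)-\max_{K_j}\Phi_y+h,\qquad v=\Phi_y(u)-\psi(y)+h.\]
Then $v_j\le h$, and $v_j\to v$ a.e. and weakly in $W^{1,p}_{\rm loc}$.

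\smallskip
\emph{Condition {\rm(i)}.} If it fails, there are $y$, $r$, and $h\in(0,1)$ such that $v\le0$ in $B_r$. Hence $|\{v_j>h/2\}\cap B_r|\to0$.
By Lemma \ref{lemenergy}(a), $v_j$ satisfies the cap inequality with parameters $(h,1)$. Lemma \ref{lemDG}, rescaled and with $\gamma=1/2$, gives $v_j\le3h/4$ in $B_{r/2}$ for large $j$.
This is impossible, since $K_j'\to K$ implies $\sup_{B_{1/j}}v_j\to h$.

\smallskip
\emph{Condition {\rm(ii)}.} If $\diam\mathcal C(y,h)<D$, then the corresponding cap of $K_j$ has diameter less than $D$ for large $j$. So $v_j$ satisfies \eqref{cap} by Lemma \ref{lemenergy}(a).
The left side of \eqref{cap} is weakly lower semicontinuous. In the limit we get \eqref{cap} for $v$, with $\{v\ge t\}$ on the right. Applying this at levels decreasing to $t$ gives \eqref{cap} itself.

\smallskip
\emph{Condition {\rm(iii)}.} Let $V_0=\max_{y\in\BB}(\Phi_y-\psi(y))$. Then $V_0\le0$ on $K$, $V_0=0$ on $X$, and $V_0-\frac12|\xi|^2$ is convex and $1$-Lipschitz.
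Given $\varepsilon>0$, mollification gives $V$ as in Lemma \ref{lemenergy}(b) with $|V-V_0|\le\varepsilon/2$. For large $j$ we have $V(u_j)\le\varepsilon$.
On $E=B_R\cap\{u\in X\}$ the indicator of $\{V(u_j)>-\varepsilon\}$ tends to $1$ a.e., so its product with $Du_j$ converges weakly to $Du$ in $L^p(E)$. Therefore
\[\int_E|Du|^p\le CR^{n-p}\varepsilon^{\min\{1,p-1\}},\]
and we let $\varepsilon\to0$.

\smallskip
Theorem \ref{liouville} now shows that $K$ is a point, which contradicts $\diam K\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We recall why $u$ is locally bounded; compare \cite{Me,BDNS}. Testing with $(1-t/|u|)_+u\,\eta^p$ and using Young's inequality gives, for $0<t<t'$,
\[\int_{\{|u|>t'\}}|Du|^p\eta^p\le\frac{Ct'}{t'-t}\int_{\{|u|>t\}}|u|^p|\nabla\eta|^p.\]
The usual De Giorgi iteration for the scalar function $|u|$ then yields
\[\|u\|_{L^\infty(B_{3/4})}\le C\|u\|_{L^p(B_1)}.\]
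The class \eqref{sys}-\eqref{ell} is invariant under translations and dilations. Iterating Proposition \ref{propmain} around each point of $B_{1/2}$ gives the estimate for any $\alpha\in(0,1)$ with $r_*^\alpha\ge1/2$.
\end{proof}

\section{Flattening procedure for singular metrics}\label{secF}

We now construct singular metrics with a rotational symmetry and show that they are bi-Lipschitz equivalent to the Euclidean metric.
The coefficient of $d\theta^2$ in these metrics may be infinite. The length of a curve is the integral of its speed, with the convention $\infty\cdot0=0$, and the term bi-Lipschitz refers to the path distances.

Let $k\ge1$ and $Z=\{(\theta,y)\in[0,1]\times\R^k:|y|\le1\}$. We call $a\in(0,k)$ \emph{admissible in dimension $k$} if there is a bi-Lipschitz homeomorphism
\[\Phi:\bigl(Z,\ |y|^{-2a}d\theta^2+|dy|^2\bigr)\longrightarrow\bigl(Z,\ d\theta^2+|dy|^2\bigr)\]
that equals the identity on $\partial Z$. A curve that is Lipschitz for the first distance has $\dot\theta=0$ a.e. where $y=0$. Hence such a $\Phi$ changes the length of every curve by a bounded factor.

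The next lemma is a variant of the constructions in \cite{Wu,RV}. We include a proof because we need the boundary values.

\begin{lem}\label{lembox}
For each $k\ge1$ there are admissible exponents arbitrarily close to $k$.
\end{lem}

\begin{proof}
\emph{Step 1: pipes.} In the unit cube of $\R^{k+1}$, let $\Gamma_1$ be the segment joining the centers of two opposite faces. Consider also the broken line that joins the centers of two adjacent faces through the center of the cube. Let $\Gamma_2$ be obtained from it by rounding the corner with an arc of radius $1/5$ and smoothing slightly.
Parametrize both curves on $[0,1]$, with unit speed on $[0,\frac14]\cup[\frac34,1]$. With a parallel orthonormal normal frame $(\mathbf n_l)$, define the two \emph{pipes}
\[P(\theta,y)=\Gamma(\theta)+\tfrac1{10}\sum_{l=1}^ky_l\,\mathbf n_l(\theta),\qquad \Gamma\in\{\Gamma_1,\Gamma_2\}.\]
They are smooth embeddings of $Z$ that meet the boundary of the cube only in their end discs. The broken line lies inside the second pipe, because $(\sqrt2-1)/5<1/10$.

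Divide the cube into $m^{k+1}$ equal cubes, with $m$ large and odd. The segment and the broken line each pass through a chain of $m$ small cubes. We lengthen both chains by the same detour.
Let $q=\lfloor m/(100k)\rfloor$, and consider the layers of small cubes parallel to the entry face. In the first layer, follow a path that starts on the axis and visits once each cube of a block of $(q+1)^k$ cubes having that cube as a corner. In the second layer, return to the axis along the same path. Repeat this $q$ times. Both chains now consist of
\[M=m+2q\bigl((q+1)^k-1\bigr)\]
distinct cubes, contained in the respective pipes. Define $a$ by $M=m^{1+a}$. Then $a<k$, and $a\to k$ as $m\to\infty$.

Fix a pipe $P$. In each cube of its chain place a pipe, scaled by $1/m$, that joins the face of entry to the face of exit. This defines a smooth embedding $f_1:Z\to Z$ by
\[P\circ f_1(\theta,y)=T_i\circ P_i(M\theta-i,O_iy)\qquad\mbox{for }\tfrac iM\le\theta\le\tfrac{i+1}M.\]
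Here each $P_i$ is one of the two pipes, $T_i$ is a similarity of ratio $1/m$, and the matrices $O_i\in O(k)$ are chosen successively so that the frames match.

\smallskip
\emph{Step 2: straightening.} Let $\phi$ be an increasing diffeomorphism of $[0,1]$ with slope $M/m$ near both ends, and let $f_0(\theta,y)=(\phi(\theta),y/m)$. Near each end, $f_0$ and $f_1$ agree up to an orthogonal map in $y$.
The first component of $f_1(\theta,0)$ has nonnegative derivative by construction. So the convex combinations of $f_0(\cdot,0)$ and $f_1(\cdot,0)$ form an isotopy of embedded arcs that is stationary near the ends.

We use two standard facts \cite[Chapters 4 and 8]{Hi}. Such an isotopy extends to an ambient isotopy. Moreover, two closed tubular neighborhoods of an arc are ambient isotopic up to a fiberwise orthogonal map. Both isotopies can be taken stationary near $\partial Z$, where the data already agree.
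They give a diffeomorphism $H$ of $Z$, equal to the identity on $\partial Z$, and a smooth $O:[0,1]\to O(k)$ with $H\circ f_0(\theta,y)=f_1(\theta,O(\theta)y)$.

Let $H'$ be a diffeomorphism of $Z$ that is the identity on $\partial Z$ and equals $(\phi(\theta),y)$ for $|y|\le1/m$. Then $S_P=P\circ H\circ H'$ is a diffeomorphism of $Z$ onto $P(Z)$ that equals $P$ on $\partial Z$. On the box $Z_i=[\frac iM,\frac{i+1}M]\times\{|y|\le\frac1m\}$ it has the form
\[S_P=T_i\circ P_i\circ L_i,\qquad L_i(\theta,y)=\bigl(M\theta-i,\ mO_iO(\theta)y\bigr).\]

\smallskip
\emph{Step 3: iteration.} For both pipes, set $\Phi_P^0=P$ and
\[\Phi_P^{j+1}=S_P\ \mbox{ on }\{|y|\ge1/m\},\qquad \Phi_P^{j+1}=T_i\circ\Phi^j_{P_i}\circ L_i\ \mbox{ on }Z_i.\]
By induction, $\Phi^j_P$ is a piecewise smooth homeomorphism of $Z$ onto $P(Z)$ that equals $P$ on $\partial Z$, and $|\Phi_P^{j+1}-\Phi_P^j|\le Cm^{-j}$.

Let $G_j=\max\{|y|,m^{-j}\}^{-2a}d\theta^2+|dy|^2$. Since $M=m^{1+a}$, the map $L_i$ would multiply lengths exactly by $m$, from $G_{j+1}$ to $G_j$, if $O$ were constant. The derivative of $O$ changes this factor by at most $(1+C|y|)^{\pm1}$.
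Near a.e. point, $\Phi_P^j$ is a composition of $l\le j$ maps of type $L_i$, then one of the four fixed maps $P$, $S_P$, and then a similarity of ratio $m^{-l}$. If $l<j$, the fixed map acts at a point with $|y|\ge1/m$.
Each $L_i$ multiplies $|y|$ by $m$, so the product of the factors $1+C|y|$ is bounded. Hence $\Phi_P^j$ pulls back the Euclidean metric to a metric $\approx G_j$, uniformly in $j$.

Let $d_j$ be the distance of $G_j$, and $d_\infty$ that of $|y|^{-2a}d\theta^2+|dy|^2$. Then
\[d_j\le d_\infty\le C(d_j+m^{-j}).\]
Indeed, take a curve of $G_j$-length $\ell$ that starts at $(\theta,y)$. It stays in $\{|y|\le\varrho\}$, where $\varrho=\min\{1,|y|+\ell+m^{-j}\}$, so $\theta$ changes by at most $\ell\varrho^a$ along it. We replace it by a curve that moves out to radius $\varrho$, changes $\theta$ there, and moves to the endpoint.

It follows that $\Phi=\lim_jP^{-1}\circ\Phi_P^j$ has the required properties.
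\end{proof}

We need the same equivalence for a closed tube of variable length. Let $\T=\R/2\pi\mathbb Z$. For $\nu\ge1$ consider on $\T\times\{\eta\in\R^k:|\eta|\le1\}$ the metrics
\[G^a_\nu=\nu^2|\eta|^{-2a}d\theta^2+|d\eta|^2,\qquad G^0_\nu=\nu^2d\theta^2+|d\eta|^2.\]

\begin{lem}\label{lemfam}
Let $a$ be admissible in dimension $k$. There are homeomorphisms $\Psi_\nu$, $\nu\ge1$, that equal the identity on $\{|\eta|=1\}$ and are bi-Lipschitz from $G_\nu^a$ to $G^0_\nu$, uniformly in $\nu$.
Moreover, for $\nu\le\nu'\le2\nu$, the $G_\nu^0$-distance between $\Psi_\nu(z)$ and $\Psi_{\nu'}(z)$ is at most $C\log(\nu'/\nu)$ for all $z$.
\end{lem}

\begin{proof}
Let $\Phi'$ act on each half of $Z$, after stretching $\theta$ by $2$, as $\Phi$ does on $Z$. Then $H=\Phi'\circ\Phi^{-1}$ is a Euclidean bi-Lipschitz map of $Z$ that fixes $\partial Z$. Extend it by the identity.
We use Alexander's trick. With the origin at the center of $Z$, put $H_\tau(z)=\tau H(z/\tau)$ for $0<\tau\le1$, and $H_0={\rm id}$. These maps are uniformly bi-Lipschitz, fix $\partial Z$, and satisfy $|H_\tau-H_{\tau'}|\le C|\tau-\tau'|$.

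For $\nu=2^{j+\tau}$, with $j\ge0$ an integer and $0\le\tau\le1$, cut $\T$ into $2^j$ equal arcs. Identify each of the resulting pieces affinely with $Z$, and let $\Psi_\nu$ act on it as $H_\tau\circ\Phi$. The two definitions at $\nu=2^{j+1}$ agree, since $H_1\circ\Phi=\Phi'$.
\end{proof}

We can now define the metrics used in Theorem \ref{thm2}. From here on $k=n-2$. Write the points of $\R^n$ as $x=(re^{i\theta},x')\in\mathbb C\times\R^k$, and set
\[t=\log r,\qquad y=x'/r,\qquad Y=e^{\kappa t}y,\]
where $\kappa\in(0,1)$ will be chosen later. We cover $\{Y\ne0\}$ by \emph{cells} $Q$. Each has a size $\ell_Q\in2^{\mathbb Z}$ and a distinguished subset $E_Q$. The cells depend on the case of Theorem \ref{thm2}.
\begin{itemize}
\item[(I)] The cells of size $\ell$ are the dyadic cubes of side $\ell$ in $[-4\ell,4\ell]^k\setminus(-2\ell,2\ell)^k$, and $E_Q=\{Y_Q\}$ is the center of $Q$. We take $a$ admissible in dimension $k$, and $a'=a$.
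\item[(II)] The cell of size $\ell$ is $\{\ell\le|Y|\le2\ell\}$, and $E_Q=\{|Y|=\ell\}$. We take $a$ admissible in dimension $k$, and $a'$ admissible in dimension $1$.
\end{itemize}
In the variable $y$, the cell $Q$ has size
\[s=s_Q(t)=e^{-\kappa t}\ell_Q.\]
Let $\rho=\frac14\min\{s,4-s\}$, and consider the disjoint open tubes
\[T_Q=\bigl\{s<4,\ \dist(y,e^{-\kappa t}E_Q)<\rho\bigr\}.\]
They lie in the cone $\{|y|<R_0\}$, where $R_0=16\sqrt k$. Define
\[g_0=\min\Bigl\{1,\frac{|y|}{R_0}\Bigr\}^a,\qquad
g=\begin{cases}g_0\,\bigl(\dist(y,e^{-\kappa t}E_Q)/\rho\bigr)^{a'}&\mbox{in }T_Q,\\ g_0&\mbox{outside the tubes},\end{cases}\]
and
\begin{equation}\label{G}
G=dr^2+|dx'|^2+r^2g^{-2}d\theta^2.
\end{equation}
This metric dominates the Euclidean one and equals it outside the cone. Inside the cone,
\[G\approx e^{2t}\bigl(dt^2+|dy|^2+g^{-2}d\theta^2\bigr).\]
Let $\Sigma$ be the closure of $\{g=0\}$.

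\begin{prop}\label{propflat}
There is a bi-Lipschitz homeomorphism $F$ from $(\R^n,G)$ onto Euclidean $\R^n$ that fixes the origin, preserves $r$, and is the identity outside the cone. The set $F(\Sigma)$ has Lebesgue measure zero.
\end{prop}

\begin{proof}
Let $G_0$ be the metric \eqref{G} with $g_0$ in place of $g$. We first pass from $G$ to $G_0$. All our maps preserve $t$, so we omit the factor $e^{2t}$.

In $T_Q$ we have $g_0\approx s^a$. Put $\nu(t)=(4/s)^a/\rho\ge1$. Then
\begin{equation}\label{slow}
|\dot s|+|\dot\rho|+\rho\,\Bigl|\frac d{dt}\log\nu\Bigr|\le C.
\end{equation}
In case (I) we use the coordinate $\eta=(y-e^{-\kappa t}Y_Q)/\rho\in\R^k$. In case (II) we use $\eta=(|y|-s)/\rho\in\R$, together with $y/|y|$. By \eqref{slow}, in $T_Q$,
\[G\approx dt^2+\rho^2G^{a'}_{\nu(t)},\qquad G_0\approx dt^2+\rho^2G^0_{\nu(t)},\]
with the additional term $s^2|d(y/|y|)|^2$ in both metrics in case (II).
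Let $F_1$ act in $T_Q$ as $\Psi_{\nu(t)}$ on $(\theta,\eta)$, leaving the other coordinates fixed.
By Lemma \ref{lemfam} and \eqref{slow}, the dependence on $t$ contributes at most $C|\dot t|$ to the speed of an image curve. The same holds for the inverse map. So $F_1$ changes the lengths of curves in $T_Q$ by a bounded factor, independent of $Q$.

Extend $F_1$ by the identity outside the tubes. This gives a homeomorphism, because $F_1$ fixes $\{|\eta|=1\}$ and moves $(\theta,y)$ by at most $C\rho$.
Given any curve, $F_1$ replaces each excursion into a tube by a curve with the same endpoints and comparable length. It leaves the rest of the curve unchanged, and there $G=G_0$. The same applies to $F_1^{-1}$. Thus $F_1$ is bi-Lipschitz from $G$ to $G_0$.

Next, let $F_0$ act in the cone as $\Psi_1$, with exponent $a$, on $(\theta,y/R_0)$, and as the identity elsewhere. For the same reasons it is bi-Lipschitz from $G_0$ to the Euclidean metric. We take $F=F_0\circ F_1$.

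Finally, every point of $\Sigma$ lies within $G$-distance $\varepsilon$ of a $G$-ball of radius $c\varepsilon$ that misses $\Sigma$, for all small $\varepsilon$. To find this ball, move in the variable $x'$ only. Hence $F(\Sigma)$ has no density points, and so it is a null set.
\end{proof}

\section{Counterexamples to continuity}\label{secC}

For a map $u=Re^{i\theta}$ with $R$ real and independent of $\theta$, the $p$-energy of $G$ in the cone is comparable to
\[\int\bigl(|\nabla_{t,y}R|^2+g^2R^2\bigr)^{p/2}\,e^{\mu t}g^{-1}\,dt\,dy,\qquad \mu:=n-p>0.\]
We look for a subsolution of the form $(1-w)_+$, with $w=0$ on $\{y=0\}$.
One may think of $w$ as a temperature, with a heat source caused by the term $g^2R^2$. In case (I) the sets $E_Q$ act as wires that conduct the heat to larger scales. In case (II) they act as insulating walls, and the cells between them carry the heat away.

On the set $\hat Q=\{(t,Y):Y\in Q,\ s_Q(t)<1\}$ we use the following coordinate $\xi$ and functions $d$ and $\tilde g$, together with an exponent $\gamma$:
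\[
\begin{array}{lllll}
{\rm(I)}&\xi=2(Y-Y_Q)/\ell_Q,&d=\max_l|\xi_l|,&\tilde g=(sd)^a,&\gamma=2a+2;\\[3pt]
{\rm(II)}&\xi=Y/\ell_Q,&d=2-|\xi|,&\tilde g=s^a\min\{d,1-d\}^{a'},&\gamma=2a.
\end{array}
\]
In both cases $0\le d\le1$ and $\tilde g\approx g$. We also set
\[\nabla=(\partial_t,\ s^{-1}\nabla_\xi),\qquad \m=e^{\mu t}s^k\tilde g^{-1},\qquad b=\max\{\tilde g,s^\gamma\}^{p-2},\]
where $\partial_t$ is taken at fixed $\xi$. On $\hat Q\times\T$, the $p$-energy density of $G$ is then comparable to
\begin{equation}\label{dens}
\bigl(|\nabla u|^2+\tilde g^2|\partial_\theta u|^2\bigr)^{p/2}\,\m\,dt\,d\xi\,d\theta.
\end{equation}
All constants in this section are independent of $Q$. Since $a<k$, $\mu>0$, and $a'<1$ in case (II),
\begin{equation}\label{finite}
\sum_Q\int_{\hat Q\cap\{t<0\}}\m\,dt\,d\xi<\infty.
\end{equation}

\begin{lem}\label{lembarrier}
Under {\rm(I)} or {\rm(II)}, one can choose $a$, $a'$, and $\kappa$ so that the following holds.
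There is a continuous function $w(t,y)$ that vanishes on $\{y=0\}$, satisfies $w\ge s_Q^\gamma$ for $Y\in Q$, and is locally Lipschitz in $\{y\ne0\}$. On each $\hat Q$ there is a vector field $J=(J_t,J_\xi)$ such that, for some $c,c_0>0$:
\begin{itemize}
\item[(a)] $w\approx-\partial_tw\approx s^\gamma$ and $|\nabla w|\le C\max\{\tilde g,s^\gamma\}$.
\item[(b)] $|J|\le Cb|\nabla w|$ and $J\cdot\nabla w\ge c\,b|\nabla w|^2$.
\item[(c)] Let $\zeta\ge0$ be bounded and locally $W^{1,p}$ in $\{\tilde g>0\}$, with $\nabla\zeta\in L^p(\m)$. If $\zeta$ vanishes at $s=1$ and for $t\ge0$, then
\[\int_{\hat Q}J\cdot\nabla\zeta\;\m\ge c_0\int_{\hat Q}b\,\tilde g^2\zeta\;\m.\]
\end{itemize}
\end{lem}

We prove the lemma in the next two subsections. In both cases we take
\[J_t=-b\,s^\gamma.\]
For fixed $\xi$, the function $\m bs^\gamma$ is $e^{\mu t}$ times a continuous piecewise power of $s$, with exponents bounded in terms of $n$ and $p$. We fix $\kappa$ so small that its logarithmic derivative in $t$ is at least $\mu/2$. Integration by parts in $t$ then gives
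\begin{equation}\label{long}
\int_{\hat Q}J_t\,\partial_t\zeta\;\m\ge\frac\mu2\int_{\hat Q}b\,s^\gamma\zeta\;\m.
\end{equation}

\subsection{The barrier in the singular case}

Assume (I), and put
\[\beta=a(2-p)-(k-a),\qquad \tau=2a-\beta>0.\]
As $a\to k$, the quantity $(a+2)\beta/a$ tends to $n(2-p)$, which is larger than $2$. By Lemma \ref{lembox} we can fix an admissible $a$ with
\begin{equation}\label{condI}
(a+2)\beta\ge2a.
\end{equation}
In particular $\beta>0$. Let $d_0=s^{(a+2)/a}$, so that $\tilde g\ge s^\gamma$ exactly when $d\ge d_0$. In $\hat Q$ we have $d_0\le s$, and $d_0^\beta\le s^2$ by \eqref{condI}.

For $Y\in Q$, let $y^*$ be the point where the ray from the center of $e^{-\kappa t}Q$ through $y$ leaves this cube. The ratio $|y^*|/s\in[2,4\sqrt k]$ is a Lipschitz function of $\xi/d$ alone. For a small $\delta>0$ define
\[w=s^\gamma+d^{2+\beta}\bigl(|y^*|^\gamma-s^\gamma\bigr),\qquad J_\xi=\delta\,b\,s^{\gamma-1}d^\beta(2-d^\tau)\,\xi.\]
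On the faces of the cubes $w=|y|^\gamma$, so $w$ is continuous. We have $\partial_tw=-\kappa\gamma w$ and
\[|\nabla_\xi w|\approx\frac{\xi}{|\xi|}\cdot\nabla_\xi w\approx s^\gamma d^{1+\beta}.\]
This gives (b). For (a) we need $s^{\gamma-1}d^{1+\beta}\le\max\{\tilde g,s^\gamma\}$.
For $d\le d_0$ this follows from $d_0\le s$. On $[d_0,1]$ both sides are multiples of powers of $d$, and the inequality holds at both endpoints.

For (c) we use the identity $\dv_\xi(d^l\xi)=(l+k)d^l$. Where $d>d_0$, the choice of $\beta$ makes $\m bd^\beta$ equal to $d^{-k}$ times a function of $t$. Therefore
\[-s^{-1}\dv_\xi(\m J_\xi)=\delta\tau\,\m\, b\,s^{\gamma-2}d^{\beta+\tau}=\delta\tau\,\m\, b\,\tilde g^2\qquad\mbox{for }d>d_0.\]
Where $d<d_0$, the function $b$ does not depend on $\xi$, and
\[\bigl|s^{-1}\dv_\xi(\m J_\xi)\bigr|\le C\delta\,\m\, b\,s^{\gamma-2}d_0^\beta\le C\delta\,\m\, b\,s^\gamma.\]
For small $\delta$ this is absorbed by half of the right side of \eqref{long}. The other half controls a multiple of $\m b\tilde g^2$ in this region, since there $\tilde g^2\le s^\gamma$.

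It remains to check the boundary terms in the integration by parts in $\xi$. The field $\m J_\xi$ is continuous across $\{d=d_0\}$. Its flux through $\{d=\varepsilon\}$ is $O(\varepsilon^{\beta+k-a})$, which tends to zero. On $\partial Q$ it points outward, so that term is nonnegative. This proves Lemma \ref{lembarrier} in case (I).

\subsection{The barrier in the degenerate case}

Assume (II), and put $q=a'(p-3)$. As $a\to k$ and $a'\to1$, the quantity $(a-1)(q-1)$ tends to $(n-3)(p-4)$, which is larger than $4$. So we can fix admissible $a$ and $a'$ with $a>1$, $q>1$, and
\begin{equation}\label{condII}
(a-1)(q-1)\ge2+2a'.
\end{equation}
Let $\chi(d)=\min\{1,(2-4d)_+\}$ and $\varphi(d)=\int_d^1z^{-q}\chi(z)\,dz$. Define
\[w=s^\gamma\min\bigl\{2^\gamma,\ 1+s^2\varphi(d)\bigr\}.\]
Then $w=s^\gamma$ near the inner sphere of $Q$ and $w=(2s)^\gamma$ near the outer one, so $w$ is continuous. Also $w\approx-\partial_tw\approx s^\gamma$.

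The gradient $\nabla_\xi w$ vanishes a.e. outside the set
\[\mathcal R=\{d<\tfrac12,\ 1+s^2\varphi(d)<2^\gamma\}.\]
In $\mathcal R$ it points in the direction of $\xi$, and $s^{-1}|\nabla_\xi w|=s^{\gamma+1}d^{-q}\chi(d)$. Moreover $d\ge cs^{2/(q-1)}$ there. So \eqref{condII} gives
\[\frac{s^{\gamma+1}d^{-q}}{\tilde g}=s^{a+1}d^{-q-a'}\le C,\qquad \frac{s^\gamma}{\tilde g}=s^ad^{-a'}\le C\qquad\mbox{in }\mathcal R.\]
This proves (a), and it shows that $b\approx\tilde g^{p-2}$ in $\mathcal R$. Hence (b) holds for
\[J_\xi=\delta\,\tilde g^{p-2}s^{\gamma+1}d^{-q}\chi(d)\,\frac{\xi}{|\xi|^k}\ \mbox{ in }\mathcal R,\qquad J_\xi=0\ \mbox{ elsewhere}.\]

By the choice of $q$, the field $\m J_\xi$ equals $\chi(d)\xi/|\xi|^k$ times a function of $t$ in $\mathcal R$. It is therefore divergence free, except where $\frac14<d<\frac12$. There we have
\[\bigl|s^{-1}\dv_\xi(\m J_\xi)\bigr|\le C\delta\,\m\, b\,s^\gamma.\]
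For fixed $t$, the set $\mathcal R$ is an annulus. The field vanishes on its inner boundary and points outward on its outer boundary, so the boundary terms are nonnegative.
Since $\tilde g^2\le s^\gamma$, property (c) follows from \eqref{long} when $\delta$ is small. This completes the proof of Lemma \ref{lembarrier}.

\subsection{The discontinuous minimizer}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: the functional.} Let $\underline R=(1-w)_+$ and $\underline u=\underline Re^{i\theta}$. Up to a null set, $\{\underline R>0\}$ is contained in the union of the sets $\hat Q$. On $\hat Q$ define the symmetric matrix
\[\mathsf a=I-\frac{\nabla w\otimes\nabla w}{|\nabla w|^2}+\frac{J\otimes J}{b\,J\cdot\nabla w}.\]
It satisfies $b\,\mathsf a\nabla w=J$, and $\mathsf a\approx I$ by Lemma \ref{lembarrier}(b). Define also
\[\omega=b\,\bigl(\mathsf a\nabla w\cdot\nabla w+c_0\tilde g^2\underline R^2\bigr)^{1-p/2}.\]
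By Lemma \ref{lembarrier}(a), the expression in parentheses is comparable to $\max\{\tilde g,s^\gamma\}^2$. Indeed, $\underline R\ge\frac12$ where $w\le\frac12$, while $s^\gamma\approx1$ and $\tilde g\le1$ where $w\ge\frac12$. Thus $\omega\approx1$.

For maps $u=(u^1,u^2)$ into $\R^2=\mathbb C$, let $\mathcal E(u)$ be the functional whose density is
\[\omega\,\Bigl(\sum_{j=1}^2\mathsf a\nabla u^j\cdot\nabla u^j+c_0\tilde g^2|\partial_\theta u|^2\Bigr)^{p/2}\m\,dt\,d\xi\,d\theta\]
on each $\hat Q\times\T$, and is the $p$-energy density of $G$ elsewhere. By \eqref{dens}, this density is comparable to that of $G$. It is invariant under $\theta\mapsto\theta_0\pm\theta$.

We transport everything by the map $F$ of Proposition \ref{propflat} and keep the same notation. Outside $\Sigma$, the map $F$ is locally bi-Lipschitz in the Euclidean sense, and it pulls back the Euclidean metric to a metric $\approx G$. Since $F(\Sigma)$ is a null set, $\mathcal E$ takes the form \eqref{fun}, with $A$ symmetric, measurable, and uniformly elliptic.

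The maps $\theta\mapsto\theta_0\pm\theta$ are isometries of $G$. They therefore become bi-Lipschitz maps that preserve $\mathcal E$ and the cylinder
\[\Omega=\{r<1,\ |x'|<R_0\}\supset B_1.\]
The map $\underline u$ is bounded, and it is locally Lipschitz outside the origin with $|D\underline u|\le C/|x|$. Since $p<n$, it belongs to $W^{1,p}(\Omega)$.

\smallskip
\emph{Step 2: the minimizer.} Let $u$ minimize $\mathcal E$ in $\underline u+W^{1,p}_0(\Omega;\R^2)$. It is unique by strict convexity. Projection onto the unit disc does not increase the energy, so $|u|\le1$.
By uniqueness, $u$ has the same symmetries as $\underline u$. Hence $u=Re^{i\theta}$ with $R$ real and independent of $\theta$.

The function $e^{i\theta}$ is locally Lipschitz outside the axis $\{r=0\}$, and the axis is removable for $W^{1,p}$. So $|R|e^{i\theta}$ is a competitor with the same energy, and thus $R\ge0$.

\smallskip
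\emph{Step 3: comparison.} Let $\zeta=(\underline R-R)_+$, extended by zero outside $\Omega$. Then $0\le\zeta\le\underline R$. The map $\phi=\zeta e^{i\theta}$ equals $\underline u-u$ where $\zeta>0$, and it belongs to $W^{1,p}_0(\Omega;\R^2)$.
By the definitions of $\mathsf a$ and $\omega$, and by Lemma \ref{lembarrier}(c),
\[\mathcal E'(\underline u)[\phi]=2\pi p\sum_Q\int_{\hat Q}\bigl(-J\cdot\nabla\zeta+c_0\,b\,\tilde g^2\underline R\,\zeta\bigr)\m\le0.\]
The sum converges absolutely by \eqref{finite}, since $J$ and $b\tilde g^2$ are bounded.

On the other hand, $\mathcal E'(u)[\phi]=0$. We subtract these two relations and use the strict convexity of the integrand. This gives $D\underline u=Du$ a.e. in $\{\zeta>0\}$. Hence $D\phi=0$, and so $\zeta=0$.

We have shown that $1-w\le R\le1$, that is,
\[|u-e^{i\theta}|\le w\qquad\mbox{a.e. in }\Omega.\]
The functions $w$ and $e^{i\theta}$ are continuous outside the axis. For each $\theta_0$, the function $w$ vanishes on the curve $\{F(re^{i\theta_0},0):0<r<1\}$, which ends at the origin. Therefore $e^{i\theta_0}$ belongs to the essential range of $u$ in every neighborhood of the origin.
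\end{proof}

\end{document}
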